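\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb, fullpage}

\newtheorem{theorem}{Theorem}[subsection]
\numberwithin{equation}{theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\def\AAA{\mathbb{A}}
\def\BB{\mathbb{B}}
\def\FF{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\Xbar}{\overline{X}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sep}{sep}

\begin{document}

\title{Resolution of turning points for overconvergent isocrystals on surfaces}
\author{Claude}
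\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kedlaya proved convexity and monotonicity inequalities for the differential
ramification breaks of an overconvergent isocrystal on a surface; a turning
point is a point where one of them is strict. We prove that the process of
blowing up turning points always terminates. Thus both inequalities become
equalities on a canonical blowup of the surface, in any rank and any positive
characteristic, with or without a Frobenius structure. We also show that the
companion subharmonicity inequality can be strict on every blowup.
\end{abstract}

\section*{Introduction}

Let $\calE$ be an overconvergent isocrystal on the complement of a strict
normal crossings divisor in a smooth projective surface over an algebraically
closed field of characteristic $p$. In \cite{swan2}, Kedlaya shows that the
partial sums of the ramification breaks of $\calE$ are convex at the nodes of
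the divisor, and that at its smooth points they decrease at least as fast as
at a general point. He calls $\calE$ \emph{clean} if equality holds
everywhere, and leaves open whether this can be arranged by blowing up
\cite[Remark~4.4.9]{swan2}. We show that it can. More precisely, \emph{every
sequence of blowups centered at turning points is finite, so that $\calE$ has
a unique minimal clean model} (Theorem~\ref{T:main}). Lisse $\ell$-adic
sheaves then have clean models as well. We also answer negatively the question
of equality in the subharmonicity theorem \cite[Remark~4.2.10]{swan2}.

The closest earlier result is Kato's construction of clean models for
characters on surfaces \cite{kato}. Kato's notion of cleanness, extended to
sheaves of higher rank by Abbes and Saito \cite{as-clean}, concerns the
nonvanishing of the refined Swan conductor. Kedlaya's notion also constrains
its residue. It is strictly stronger already in rank one, and can be destroyed
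by a further blowup (Example~\ref{E:dwork}). The analogous theorem for complex
connections is due to Mochizuki \cite{mochizuki} and Kedlaya
\cite{goodformal}. In characteristic $p$, the semistable reduction theorem
\cite{semi4} and its version without Frobenius structure \cite{families}
remove the wild ramification after an alteration. We use them only to describe
the breaks locally by a Galois representation.

As in \cite{goodformal}, we study the valuation defined by a hypothetical
infinite sequence of blowups. The inequalities of \cite{swan2} yield a
numerical invariant which cannot increase, except at certain \emph{wild}
steps, where the multiplicity of the exceptional divisor acquires a factor of
$p$. The main point is to show that infinitely many wild steps end at a point
which is not a turning point. Constituents whose breaks tend to zero along the
valuation are treated by a symmetry under translations. The others are
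governed by fixed differential forms, which we show can produce turning points
at only finitely many consecutive wild steps.

We obtain no bound on the number of blowups, and we do not treat varieties of
dimension greater than two. Terminology not explained here is that of
\cite{swan2}.

\section{Turning points and blowups}

In this section, we recall the results of \cite{swan2} and use them to
constrain infinite sequences of turning points.

\setcounter{theorem}{0}
\begin{hypothesis} \label{H:main}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $K$
be a complete nonarchimedean field of characteristic $0$ with residue field
$k$. Extending $K$ does not change breaks, so we take $K$ algebraically
closed. Let $\Xbar$ be a smooth irreducible projective surface over $k$, let
$D$ be a strict normal crossings divisor, and let $\calE$ be an overconvergent
isocrystal of rank $d$ on $X = \Xbar \setminus D$. A \emph{model} is a surface
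obtained from $\Xbar$ by blowing up closed points above $D$; its
\emph{boundary} is the reduced preimage of $D$.
\end{hypothesis}

\subsection{Variation of breaks}

\begin{defn}
For $u$ a divisorial valuation, let $b_1(u) \geq \dots \geq b_d(u)$ be the
differential ramification breaks of $\calE$. We scale them to be homogeneous
of degree $1$ in $u$, with the natural normalization when $u$ is the order of
vanishing along a divisor. Put $B_i = b_1 + \dots + b_i$. An index $i$ is a
\emph{vertex} for a divisor $Z$ if $i=d$ or $b_i(Z) > b_{i+1}(Z)$.

Let $z$ be a point of a boundary component $Z$. By \emph{coordinates} at $z$
we mean regular parameters $(s,y)$ of the completed local ring such that $s$
defines $Z$. Let $v_r$ be the monomial valuation with $v_r(s)=1$ and
$v_r(y)=r$. For $0 \leq r \leq 1$, it is independent of the coordinates. Let
$-\nu_i(z)$ be the right slope of $r \mapsto B_i(v_r)$ at $0$.
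\end{defn}

The following is \cite[Theorems~3.4.6, 4.3.2 and 4.2.7]{swan2}.
\begin{theorem}[Kedlaya] \label{T:kedlaya}
On any model, the following statements hold.
\begin{enumerate}
\item[(a)] Let $s,y$ be regular parameters at a point near which the boundary
is contained in $sy=0$. On monomial valuations $u$, the function $d!\,B_i(u)$
is the maximum of finitely many integral linear forms in $u(s),u(y)$.
\item[(b)] For each boundary component $Z$ there are integers
$\ell_i(Z) \geq 0$, indexed by the vertices and nondecreasing in $i$, such
that $\nu_i(z) \geq \ell_i(Z)$ whenever $z \in Z$ is a smooth point of the
boundary. Equality holds for almost all $z$.
\item[(c)] If $Z$ has genus $g$, then
$\sum_{z \in Z} (\ell_d(Z) - \nu_d(z)) \geq (2-2g)\ell_d(Z) - Z^2 B_d(Z)$.
\end{enumerate}
\end{theorem}

\begin{defn}
A node of the boundary is a \emph{hidden turning point} if some $B_i$ is not
linear in (a). A smooth point of the boundary is an \emph{exposed turning
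point} if some inequality in (b) is strict. A model is \emph{clean} if it has
no turning points.
\end{defn}

\begin{example} \label{E:dwork}
Consider the Dwork isocrystal $\calL_{y/s^n}$ along $s=0$, for $n>0$. Its
refined Swan conductor $s^{-n}(dy - ny\,ds/s)$ has no zero, so it is clean in
Kato's sense. If $p \nmid n$, then $\nu_1$ equals $1$ at $y=0$ and $0$
elsewhere, so the origin is a turning point. If $p \mid n$, there is no
turning point, but blowing up the origin replaces $n$ by $n-1$ and creates
one.
\end{example}

\subsection{Tame and wild steps}

\begin{defn} \label{D:step}
Let $z$ be a smooth point of the boundary. Blow up $z$, then finitely many
nodes above $z$, and let $z'$ be a smooth point of the new boundary above $z$.
The component $Z'$ through $z'$ corresponds to $v_r$ for some
$r = m/n \in (0,1]$, in lowest terms. We call $(z,z')$ a \emph{step of type
$r$}. It is \emph{wild} if $p \mid n$, and \emph{tame} otherwise.

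Given coordinates $(s,y)$ at $z$, there are coordinates $(s',y')$ at $z'$ with
\begin{align}
s &= s'^n, & y &= s'^m(c+y') && \text{(tame step)}, \label{eq:tame} \\
s &= s'^n(c+y'), & y &= s'^m && \text{(wild step)}. \label{eq:wild}
\end{align}
Here $c \in k$, and $c \neq 0$ unless $r=1$. For nonzero
$f \in k[[s,y]][1/s]$, let $w_z(f)$ be its Weierstrass degree, i.e., its
number of zeros in the disc $|y|<1$ over $\overline{k((s))}$. The initial form
of $f$ for $v_r$ has degree at most $w_z(f)$ in $y$, and is a monomial times a
polynomial in $y^n/s^m$. Hence
\begin{equation} \label{eq:weierstrass}
w_{z'}(f) \leq w_z(f)/n.
\end{equation}
\end{defn}

\begin{lemma} \label{L:tame}
Let $z$ be a smooth point of the boundary.
\begin{enumerate}
\item[(a)] Each $B_i(v_r)$ is convex and nonincreasing in $r$, and
$d!\,\nu_i(z) \in \ZZ_{\geq 0}$.
\item[(b)] For a tame step $(z,z')$ of type $m/n$, we have
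$\nu_i(z') \leq \nu_i(z)$ for all $i$. If $n>1$ and $z'$ is a turning point,
then one of these inequalities is strict.
\end{enumerate}
\end{lemma}
\begin{proof}
Use algebraic coordinates. Part (a) follows from Theorem~\ref{T:kedlaya}(a),
because the breaks along $y=0$ vanish.

For (b), let $-\nu_i^-$ be the left slope of $B_i(v_r)$ at $r=m/n$, so that
$\nu_i^- \leq \nu_i(z)$. Write $\ell_i = \ell_i(Z')$. If $m=n=1$, we claim
that for every vertex $i$ for $Z'$,
\begin{equation} \label{eq:proximity}
\sum_{z''} (\nu_i(z'') - \ell_i) \leq \nu_i^- - \ell_i,
\end{equation}
where $z''$ runs over the points of $Z'$ other than the node. For $i=d$, this
is Theorem~\ref{T:kedlaya}(c), since $Z'^2=-1$ and at the node
$-\nu_d = B_d(Z') + \nu_d^-$. For $i<d$, we twist as in the proof of
\cite[Theorem~4.3.2]{swan2}. Choose a rational number
$a \in (b_{i+1}(Z'), b_i(Z'))$ with numerator and denominator prime to $p$,
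and let $\calF$ be the pushforward of $\calL_{s^{-a}}$ from the Kummer cover
on which it is defined. At the valuations used to compute the slopes in
question, the Swan conductor of $\calE \otimes \calF$ is
$\rank(\calF)(B_i(u) + (d-i)a\,u(s))$. Thus \eqref{eq:proximity} follows from
the case already treated.

For general $m/n$, pass to the tame cover $s=s'^n$, which does not change
breaks. In the coordinates $(s', y/s'^{m-1})$, the step has type $1$ and the
same left slopes. The point $z'$ has $n$ preimages, at which the cover is
\'etale. The summands in \eqref{eq:proximity} are nonnegative, so
\[
\nu_i(z') \leq \nu_i^- - (n-1)(\nu_i(z') - \ell_i).
\]
This proves (b) at the vertices. Between consecutive vertices (counting $0$ as
one), the ordering of the breaks makes $\nu_i(z')$ convex in $i$ and $\nu_i^-$
concave in $i$. Hence $\nu_i(z') \leq \nu_i^-$ for all $i$.
\end{proof}

\subsection{The limit valuation}

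\begin{prop} \label{P:chain}
Suppose that there is an infinite sequence of blowups, each centered at a
turning point. Then there are exposed turning points $z_j \in Z_j$ for
$j \geq 0$ such that each $(z_{j-1},z_j)$ is a step, say of type
$r_j = m_j/n_j$. Infinitely many of these steps are wild, and with
$N_j = n_1 \cdots n_j$, we have $\sum_j r_j/N_{j-1} < \infty$.
\end{prop}
\begin{proof}
Each model has finitely many turning points. By K\"onig's lemma, there is an
infinite chain of turning points, each on the exceptional curve of the
previous one. The chain cannot consist of nodes from some point on. Indeed,
the $B_i$ have finitely many corners on the cone of a node, all rational, and
these are eventually rays of the subdivision. The smooth points in the chain
give the $z_j$.

By Lemma~\ref{L:tame}(a), the nonnegative numbers
$S_j = N_j^{-1} \sum_i B_i(Z_j)$ are nonincreasing. They decrease strictly,
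because some $\nu_i(z_{j-1})$ is positive. If $n_j=1$, integrality gives
$S_{j-1} - S_j \geq 1/(d!\,N_{j-1})$. The indices with $n_j>1$ contribute at
most $2$ to $\sum_j 1/N_{j-1}$. This sum therefore converges, and in
particular $n_j>1$ infinitely often. By Lemma~\ref{L:tame}(b), infinitely many
steps are wild.
\end{proof}

\begin{hypothesis} \label{H:chain}
Until the end of Section~\ref{sec:wild}, fix a sequence as in
Proposition~\ref{P:chain}. Call $j$ \emph{wild} if $p \mid n_j$, and put
$\epsilon_j = \sum_{i>j} r_i/N_{i-1}$, so that $\epsilon_j \to 0$.
\end{hypothesis}

\begin{defn} \label{D:limit}
Let $R_j$ be the completed local ring at $z_j$, and let $(t,x)$ be coordinates
at $z_0$. Put $F = \bigcup_j R_j[1/t]$. By \eqref{eq:weierstrass}, every
nonzero element of $F$ is a unit in some $R_j[1/t]$. Hence $F$ is a field with
henselian valuation ring $\bigcup_j R_j$. Its valuation $v$, normalized by
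$v(t)=1$, has rational values and residue field $k$.

Let $U_j$ be the set of continuous multiplicative seminorms on $R_j$ with
$|t|=e^{-1}$. Then $U_0$ is the Berkovich open unit disc over
$\kappa = k((t))$, and the $U_j$ form a basis of neighborhoods of $v$. A
finite separable extension $L$ of $F$ defines a finite \'etale cover of $U_j$
for $j$ large. Each $f \in L^\times$ has \emph{constant absolute value} on
this cover for $j$ large, as one sees from the Newton polygon of its minimal
polynomial.

By a \emph{representation} we mean a continuous representation of
$\Gal(F^{\sep}/F)$ over $K$ with finite image. It defines a local system on
$U_j$ for $j$ large, and so has breaks at the divisorial points of $U_j$.
\end{defn}

\section{Representations and polydiscs}

We next replace $\calE$ by a representation, and compute the breaks of the
latter using polydiscs in characteristic $p$.

\subsection{A representation with the same breaks}

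We use the following theorem of Kedlaya \cite[Theorem~3.1.3]{families}. For
$F$-isocrystals, it is contained in the semistable reduction theorem
\cite[Theorem~2.4.4]{semi4}.

\begin{theorem}[Kedlaya] \label{T:regular}
There is an alteration $Y \to X$, with $Y$ the complement of a strict normal
crossings divisor in a smooth proper variety, such that the pullback of
$\calE$ is regular along each boundary component. That is, on the generic
fibre of the corresponding relative annulus, the derivation in the direction
of the annulus satisfies the Robba condition.
\end{theorem}

The next construction is a version, over a neighborhood of $v$, of the wild
monodromy representation considered in \cite{families}.

\begin{prop} \label{P:companion}
There are a representation $V$ and an integer $m>0$ such that, for $j$ large,
$V$ and $\calE^{\oplus m}$ have the same breaks at all divisorial points of
$U_j$.
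\end{prop}
\begin{proof}
Call an isocrystal \emph{tame} along a divisor if its breaks there vanish.
Equivalently, it is trivial on the $p$-adic \emph{generic polydiscs}: the open
polydiscs of intrinsic radius $1$ around the generic points of the relative
annulus, with $|s|$ close to $1$. More generally, the breaks are determined by
the restrictions to these polydiscs.

Regularity implies tameness. Indeed, by the Robba condition, the module has
Frobenius antecedents of all orders $a$ in the variable $s$
\cite[Chapter~10]{book}. By integrability, they inherit the action of the
other derivation, with the same radii. If the highest break is $b$, the $a$-th
antecedent is thus solvable with highest break $b/p^a$. This lies in
$\frac{1}{d!}\ZZ$ for all $a$, so $b=0$.

By Theorems~\ref{T:regular} and~\ref{T:kedlaya}(a), $\calE$ is tame along
every divisorial valuation of $k(Y)$. Tameness is preserved by finite
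extensions, whose lifts map generic polydiscs into generic polydiscs. It also
descends along Frobenius, which replaces radii close to $1$ by their $p$-th
roots. So there is a finite Galois extension $L_0$ of $k(X)$ over which
$\calE$ is everywhere tame. Put $G = \Gal(L_0F/F)$. Its wild inertia subgroup
$G_1$ is its unique Sylow $p$-subgroup.

Take an equivariant smooth projective model of $L_0$ over $\Xbar$ with normal
crossings boundary. As $v$ has rational values, after further equivariant
blowups its center $z'$ is a smooth point of the boundary. Let $(s,y)$ be
coordinates there, and realize $\calE$ on the $p$-adic space
$A = \{\epsilon < |s| < 1,\ |y|<1\}$. By tameness and the maximum principle,
for $\epsilon$ close to $1$, the Taylor series at each point $(s_0,y_0)$ of
$A$ converges for $|s/s_0-1|<1$, $|y|<1$.

Each $g \in G_1$ fixes $z'$, and $g(s)/s$ takes the value $1$ there. A lift of
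$g$ therefore moves each point of $A$ within this region of convergence.
Comparing the Taylor isomorphism $g^*\calE \cong \calE$ with the descent
isomorphism gives a horizontal automorphism $\tau(g)$ of $\calE|_A$,
independent of the lift. Both isomorphisms satisfy the cocycle condition, and
Taylor isomorphisms commute with horizontal maps, so $\tau$ is an action of
$G_1$. Its character is constant because $A$ is connected, and is invariant
under conjugation by $G$. By Clifford's theorem, there is a representation $V$
of $G$ with $V|_{G_1} \cong \tau^{\oplus m}$ for some $m$.

For $j$ large, every valuation $u'$ on the cover of $U_j$ defined by $L_0F$ is
centered at $z'$. Suppose that $u'$ is divisorial, and let $u \in U_j$ be its
image. The extension of completions lifts to a finite \'etale Galois cover of
annuli. Let $\BB$ be a generic polydisc for $u$, and let $\BB'$ be the
component of its preimage through the generic point for $u'$. On $\BB$, the
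nonzero coefficients of the characteristic polynomial of a coordinate for $u'$
vary by relative amounts less than $1$. By continuity of roots and
connectedness, the same holds for that coordinate on $\BB'$. Thus $\BB'$ lies
in the generic polydisc for $u'$, and its stabilizer is wild, hence contained
in $G_1$. So $\calE$ is trivial on $\BB'$, and by construction the stabilizer
acts on its horizontal sections through $\tau$. It follows that
$\calE^{\oplus m}$ and the connection attached to $V$ are isomorphic on $\BB$.
\end{proof}

\subsection{Breaks and polydiscs}

From now on, all analytic spaces are in characteristic $p$. We write $\calL_f$
for the rank one local system attached to the cover $w^p-w=f$. It is trivial
if $|f|<1$ everywhere. If $f$ is a linear form on an open polydisc centered at
$0$, this condition is also necessary.

\begin{defn}
A \emph{point} of $U_j$ is a continuous homomorphism $Q$ from $R_j$ to a
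complete algebraically closed field $C$ with $|t(Q)|=e^{-1}$. It \emph{lies
over} the induced seminorm. Given coordinates $(s,y)$ at $z_j$, these points
form the product of the circle $|s| = e^{-1/N_j}$ and the disc $|y|<1$. For
$\rho,\rho' \leq 1$, put
\[
\BB_j(Q;\rho,\rho') = \{|s/s(Q)-1|<\rho,\ |y-y(Q)|<\rho'\}, \qquad
\BB_j(Q,\rho) = \BB_j(Q;\rho,\rho).
\]
The latter is independent of the coordinates. By \eqref{eq:tame} and
\eqref{eq:wild}, it equals $\BB_{j-1}(Q;\rho,\rho e^{-r_j/N_{j-1}})$. Hence
\begin{equation} \label{eq:squeeze}
\BB_i(Q,\rho e^{-\epsilon_i}) \subseteq \BB_j(Q,\rho) \subseteq \BB_i(Q,\rho)
\qquad (i \leq j).
\end{equation}
In particular, if $Q$ lies over $v$, then so does every point of
$\BB_i(Q,e^{-\epsilon_i})$.

Now let $z \in Z_j$ be any smooth point of the boundary, with coordinates
$(s,y)$. For small rational $\delta>0$, let $u(z,\delta)$ be the monomial
valuation taking $t$ to $1$ and $y$ to $\delta$. For $Q$ lying over it, put
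\[
\BB_Q(\rho) = \{|s/s(Q)-1|<\rho,\ |y/y(Q)-1|<\rho\}.
\]
\end{defn}

By Xiao's theorem \cite{xiao}, the differential breaks of a representation are
its logarithmic breaks in the sense of Abbes and Saito \cite{as}. These are
computed by tubular neighborhoods of the logarithmic diagonal
\cite[\S 1]{saito}. In our notation, this says the following.

\begin{theorem} \label{T:as}
For $Q$ over $u(z,\delta)$ and $\rho<1$, the number of breaks of a
representation $V$ along $u(z,\delta)$ which are at most $-\log \rho$ equals
$\dim H^0(\BB_Q(\rho),V)$.
\end{theorem}

\begin{defn}
We say that $z_j$ is \emph{ordinary} for $V$ if, for almost all $z \in Z_j$
and every $b>0$, the breaks greater than $b$ along $u(z_j,\delta)$ and along
$u(z,\delta)$ coincide for all sufficiently small $\delta$.

For $P$ lying over $v$, let $e^{-\beta_j}$ be the largest $\rho \leq 1$ such
that $V$ is trivial on $\BB_j(P,\rho)$. It does not depend on $P$, since the
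polydisc is obtained by base change from the completion of $F$. By
\eqref{eq:squeeze}, the $\beta_j$ are nonincreasing. We call their limit
$\beta(V)$ the \emph{limit break} of $V$.
\end{defn}

\subsection{Linearization}

Saito proved that exactly at a break, monodromy is given by linear
Artin-Schreier equations \cite{saito}. We need such a description on a
polydisc which is larger by a definite amount. For characters, compare
\cite{kls}.

\begin{lemma} \label{L:linear}
For each power $q$ of $p$, there exists $c \in (0,1/2)$ with the following
property. Let $V$ be a local system on the open polydisc $\BB(e^\eta)$ of
radius $e^\eta>1$ in $\AAA^n_C$, with monodromy group of order dividing $q$.
Suppose that $V$ is trivial on every open subpolydisc of radius $1$, over
every extension of $C$. Then on $\BB(e^{c\eta})$, $V$ is a direct sum of local
systems $\calL_\theta$ for linear forms $\theta$ with coefficients of absolute
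value at most $1$.
\end{lemma}
\begin{proof}
First let $V$ be a character of order $p$. On a closed polydisc of radius
$R \in (e^{2\eta/3}, e^\eta)$, write $V = \calL_f$ for a polynomial $f$ none
of whose monomials is a $p$-th power. Expand $f$ around a generic point of
radius $R$. The linear terms have largest coefficient $|f|_R/R$, and the terms
of degree $l$ have coefficients at most $|f|_R/R^l$. If $|f|_R>R$, then on a
polydisc of radius slightly greater than $R/|f|_R$, only the linear terms
matter, and $V$ is nontrivial. This contradicts the hypothesis, so
$|f|_R \leq R$. Hence the linear coefficients of $f$ have absolute value at
most $1$, and the other terms are less than $1$ on $\BB(e^{\eta/3})$. This
proves the lemma for characters of order $p$.

In general, we claim that for a suitable $c$, there is an \'etale isogeny
$\pi$ of the additive group $\AAA^n_C$ such that $V$ is trivial on the
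identity component of $\pi^{-1}\BB(e^{c\eta})$. Granting this, the monodromy
on $\BB(e^{c\eta})$ is a subquotient of $\ker \pi$, hence elementary abelian,
and the first paragraph finishes the proof.

We prove the claim by induction on $q$. Choose a character $\chi$ of order $p$
of the monodromy group. After an integral linear change of coordinates,
$\chi = \calL_{\gamma h_1}$ on $\BB(e^{\eta/3})$ with $|\gamma| \leq 1$. The
isogeny
\[
\pi_1(h_1,\dots,h_n) = (\gamma^{p-1}h_1^p - h_1, h_2,\dots,h_n)
\]
kills $\chi$. It maps $\BB(e^{\eta/(3p)})$ into $\BB(e^{\eta/3})$, and open
polydiscs of radius $1$ into open polydiscs of radius $1$. So the induction
hypothesis applies to $\pi_1^*V$ and gives an isogeny $\pi_2$. For every $R$,
the identity component of $\pi_1^{-1}\BB(R)$ is contained in $\BB(R)$. We may
therefore take $\pi = \pi_1 \circ \pi_2$.
\end{proof}

\section{Variation at a wild step} \label{sec:wild}

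In this section, we show that wild steps produce ordinary points. The argument
depends on whether the limit break vanishes.

\subsection{Limit break zero}

The use of translations near a point of type 4 is borrowed from
\cite{curves}. Fix a point $\overline{v}$ above $v$ in the open unit disc over
the completion of $\overline{\kappa}$. It is not of type 2 or 3, in view of
the residue field and value group of $v$. It is not of type 1, by the remark
following \eqref{eq:squeeze}. Hence it has type 4, with some radius
$\sigma>0$.

\begin{lemma} \label{L:structure}
Let $V$ be irreducible with $\beta(V)=0$. On some disc containing
$\overline{v}$, either $V$ is trivial, or $\sigma = |t|^a$ with $a \in \QQ$
and $V \cong \bigoplus_l \calL_{\gamma_l t^{-a}x}$ with all
$\gamma_l \in k^\times$.
\end{lemma}
\begin{proof}
Let $P=(t,x)$ lie over $\overline{v}$. The points $(t,x+h)$ with $|h|<\sigma$
lie over $\overline{v}$ too. They form an open disc in $U_j$, which must lie
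in $\BB_j(P,1)$. By the Schwarz lemma, those with $|h|<\rho\sigma$ lie in
$\BB_j(P,\rho)$. Since $\beta(V)=0$, it follows that $V$ is trivial on the
disc $|h|<\sigma$.

Points of type 4 on smooth curves have bases of neighborhoods consisting of
discs \cite[\S 3.6]{berkovich}. So over a small disc around $\overline{v}$,
the Galois cover cut out by $V$ is a disc, say with coordinate $w$, and its
group is a $p$-group. If this group is nontrivial, the largest open disc
around a given point over which the cover splits has radius
$|dx/dw| \min_{g \neq 1}|g(w)-w|$. The functions appearing here have no zeros
on a disc, so this radius is constant. It is therefore at least $\sigma$
everywhere.

Apply Lemma~\ref{L:linear} with $n=1$, taking as origin a rational point close
enough to $\overline{v}$. On a smaller disc around $\overline{v}$, we get
$V \cong \bigoplus_l \calL_{c_l x}$ with $|c_l|\sigma \leq 1$. If
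$|c|\sigma<1$, then $\calL_{cx}$ is trivial near $\overline{v}$. So we may
take each $c_l$ to be either $0$ or a monomial in $t$ of absolute value
$1/\sigma$. Finally, the monodromy group at $\overline{v}$ is normal in that
of $V$. By irreducibility, if some $c_l$ is $0$, then $V$ is trivial near
$\overline{v}$.
\end{proof}

\begin{prop} \label{P:zero}
If $V$ is irreducible with $\beta(V)=0$, then $z_j$ is ordinary for $V$ for
all sufficiently large wild $j$.
\end{prop}
\begin{proof}
Let $(s,y)$ be coordinates at $z_{j-1}$. For rational $r \in (0,r_j]$, let
$W_r \subset U_{j-1}$ be the locus $|y| \leq |s|^r$. Identify $U_0$ with the
valuative tree at $z_0$ relative to $t$ \cite{fj}, \cite[\S 7]{jonsson}. Then
$W_r$ consists of the point defined by $v_r$ and all the branches at that
point except the one towards the root. Over $\overline{\kappa}$, it is thus a
union of conjugate closed discs. Let $\sigma_j$ be their radius for $r=r_j$.
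The discs containing $\overline{v}$ shrink to $\overline{v}$ as
$j \to \infty$, so $\sigma_j$ decreases to $\sigma$.

For $h \in C$ with $|h| \leq \sigma_j$, the translation $T_h(t,x) = (t,x+h)$
is therefore an automorphism of the two-dimensional affinoid formed by the
points of $W_r$. It permutes the residue classes $\BB_{j-1}(Q;1,|s|^r)$. By
the Schwarz lemma,
\begin{equation} \label{eq:translate}
T_h \BB_{j-1}(Q;\rho,\rho|s|^r) = \BB_{j-1}(T_hQ;\rho,\rho|s|^r)
\qquad (\rho \leq 1,\ 0< r \leq r_j).
\end{equation}

Let $z \in Z_j$ be a smooth point of the boundary. Choose points $Q,Q'$ over
$u(z_j,\delta)$ and $u(z,\delta)$, with values in a common extension of
$\overline{\kappa}$, both in the disc of radius $\sigma_j$ containing
$\overline{v}$. Then $Q' = T_hQ$ with $|h| \leq \sigma_j$. Because
$p \mid n_j$, formula \eqref{eq:wild} shows that whenever
$\rho^{p-1} \leq e^{-\delta}$,
\begin{equation} \label{eq:shape}
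\BB_Q(\rho) = \BB_{j-1}(Q;\rho e^{-\delta},\rho|s|^{r_j}),
\end{equation}
and likewise for $Q'$. Applying \eqref{eq:translate} with
$r = r_j - N_{j-1}\delta$, we get $T_h\BB_Q(\rho) = \BB_{Q'}(\rho)$.

In the first case of Lemma~\ref{L:structure}, $V$ is trivialized by a finite
Galois extension $\kappa'$ of $\kappa$. The corresponding cover is pulled back
along $t$, so it has the same monodromy group on $\BB_Q(\rho)$ and on
$\BB_{Q'}(\rho)$. We conclude by Theorem~\ref{T:as}.

In the second case, choose a power $q$ of $p$ with $qa \in \ZZ_{(p)}$. Then
$V$ is trivialized by a finite Galois extension $\kappa'$ of $\kappa$
containing $t^{qa}$, together with the Artin-Schreier covers defined by
$f_l = (\gamma_l t^{-a}x)^q$. Put $\rho_j = (\sigma/\sigma_j)^{1/2}$. By
\eqref{eq:shape} and the Schwarz lemma, $\BB_Q(\rho_j)$ contains $T_{h'}Q$ for
$|h'| < \rho_j e^{-\delta}\sigma_j$. For small $\delta$, this radius exceeds
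$\sigma$. So $V$ has no nonzero section on $\BB_Q(\rho_j)$, nor on
$\BB_{Q'}(\rho_j)$. It remains to compare monodromy groups for
$\rho \leq \rho_j$. For this, it suffices to show that
\[
T_h^*f_l - f_l = (\gamma_l h)^q t^{-qa}
\]
varies by less than $1$ on $\BB_Q(\rho_j)$. This function has absolute value
at most $\rho_j^{-2q}$, so we need $|t/t(Q)-1| < \rho_j^{2q}$.

Fix $i$ with $pq \mid N_i$, which is possible as infinitely many steps are
wild. For $s_i$ an equation of $Z_i$, write $t = c\,s_i^{N_i}(1+f)$, with
$c \in k^\times$ and $f$ in the maximal ideal of $R_i$. For $j>i+1$, on
$\BB_Q(\rho_j)$ we have $|s_i/s_i(Q)-1|<\rho_j$ and
$|f| \leq e^{-1/N_{i+1}}$. Since $\rho_j \to 1$, the required inequality holds
for large $j$.
\end{proof}

\subsection{Positive limit break}

\begin{defn}
A \emph{form} is an element of $F^{\sep}dt \oplus F^{\sep}dx$. We evaluate
forms at points of the cover of $U_j$ defined by a finite Galois extension $L$
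of $F$ containing their coefficients. At a point $Q$, let $\|\cdot\|_{i,Q}$ be
the norm with orthonormal basis $ds/s, dy$, for coordinates $(s,y)$ at $z_i$.
For $Q$ over $u(z,\delta)$, let $\|\cdot\|_Q$ be the norm with orthonormal
basis $ds/s, dy/y$, for coordinates at $z$.

By \eqref{eq:squeeze}, for $P$ over $v$, the norms $\|\cdot\|_{i,P}$ decrease
to a norm $\|\cdot\|_\infty$, which is Galois invariant. Similarly, for
$z \in Z_j$ with $j>i$, and $Q$ over $u(z,\delta)$ with $\delta$ small,
\begin{equation} \label{eq:norms}
e^{-2\epsilon_i}\|\theta\|_{i,Q} \leq \|\theta\|_Q \leq \|\theta\|_{i,Q}.
\end{equation}
For fixed $\theta$ and $i$, we have $\|\theta\|_{i,Q} = \|\theta\|_{i,P}$ once
$j$ is large. Hence $\|\theta\|_Q \to \|\theta\|_\infty$ as $j \to \infty$.
\end{defn}

\begin{prop} \label{P:forms}
Let $V$ be irreducible with $\beta(V)>0$. There are nonzero forms
$\theta_1,\dots,\theta_{\dim V}$ such that for $j$ large, $z \in Z_j$ a smooth
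point of the boundary, and $Q$ over $u(z,\delta)$ with $\delta$ small, the
breaks of $V$ along $u(z,\delta)$ are the numbers $\log\|\theta_l\|_Q$.
\end{prop}
\begin{proof}
Let $P$ be the point over $v$ with values in the completion of $F^{\sep}$.
Every point of $\BB_i(P,e^{-\epsilon_i})$ lies over $v$, so $V$ is trivial on
every subpolydisc of radius $e^{-\beta_i}$. For $i$ large, the monodromy on
this polydisc is a $p$-group, because the tame part of the cover is obtained
by extracting a root of $s$. Take $c$ as in Lemma~\ref{L:linear}, and fix $i$
so large that $3\epsilon_i < c(\beta_i - \epsilon_i)$. Then
\begin{equation} \label{eq:decomp}
V \cong \bigoplus_l \calL_{\theta_l}
\end{equation}
on $\BB_i(P,e^{-\beta_i+3\epsilon_i})$, where the $\theta_l$ are linear in
$s/s(P)-1$ and $y-y(P)$. By approximation, we may take their coefficients in
some $L$, and identify them with forms. The monodromy group on $\BB_i(P,\rho)$
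is normal in that of $V$, since the polydisc is defined over the completion of
$F$. By irreducibility, $\|\theta_l\|_{i,P} = e^{\beta_i}$ for every $l$.

Choose $\rho_1$ with
$-\beta_i+2\epsilon_i < \log\rho_1 < -\beta_i+3\epsilon_i$. The closed
polydiscs of radius $\rho_1$, in the coordinates at $z_i$, form a family over
the cover of $U_j$ defined by $L$. Both sides of \eqref{eq:decomp} are defined
on this family. Take a finite Galois cover trivializing both. After enlarging
$L$, the components of its fibre over $v$ are geometrically connected. Being
compact, they remain separated over a neighborhood of $v$. So the monodromy
groups of nearby fibres are contained in that of the fibre over $v$, up to
conjugation. Thus for $j$ large, \eqref{eq:decomp} holds on $\BB_i(Q,\rho_1)$
for all $Q$ as in the statement.

Now expand the function $\theta_l$ in the coordinates of $\BB_Q(1)$. It is
bounded there by $e^{\beta_i}$, and $e^{\beta_i}\rho_1^2<1$, so its nonlinear
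terms may be discarded on $\BB_Q(\rho_1)$. For $\rho \leq \rho_1$, it follows
that $\calL_{\theta_l}$ is trivial on $\BB_Q(\rho)$ if and only if
$\rho\|\theta_l\|_Q \leq 1$. Since $\rho_1\|\theta_l\|_Q>1$ by
\eqref{eq:norms}, Theorem~\ref{T:as} gives the result.
\end{proof}

\subsection{Differential forms}

\begin{defn}
For each large $j$, choose an extension to $L$ of the valuation of $Z_j$. For
$z \in Z_j$, choose extensions of the $u(z,\delta)$ which converge to it as
$\delta \to 0$. Along these, a nonzero function has absolute value
$|f|_0\, e^{-\ord_z(f)\delta}$ for small $\delta$. For $f \in R_j[1/t]$, we
have $\ord_{z_j}(f) = w_{z_j}(f)$.

In coordinates at $z_j$, write a nonzero form as $\theta = A\,dy + B\,ds/s$.
Its \emph{leading coefficient} is $B$ if $|B|_0 \geq |A|_0$, and $A$
otherwise. The alternative, and the order at $z_j$ of the leading coefficient,
are independent of the coordinates. For almost all $z \in Z_j$, the norm of
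$\theta$ at $u(z,\delta)$ equals $|B|_0$ in the first case and
$|A|_0e^{-\delta}$ in the second. We call $z_j$ \emph{ordinary} for $\theta$
if the same formula holds at $z=z_j$.
\end{defn}

The next lemma is an instance of Giraud's normal form \cite{giraud}.

\begin{lemma} \label{L:giraud}
Let $h$ be one of a pair of coordinates at $z_i$. For every wild $j>i$, there
are coordinates $(s,y)$ at $z_j$ in which $dh$ is a unit of $R_j[1/t]$ times
either $ds$ or $dy$.
\end{lemma}
\begin{proof}
We show by induction that modulo $p$-th powers, $h$ has one of the forms $s^a$
with $p \nmid a$, or $s^ay$, in suitable coordinates at each $z_j$. A step with
$c=0$ in \eqref{eq:tame} preserves each form. Any other step, in particular
any wild step, gives $s'^{a'}(c+y')^{a''}$ with $c \neq 0$, where $a'$ and
$a''$ are not both divisible by $p$. If $p \nmid a'$, we absorb the unit into
$s'$. If $p \mid a'$, we subtract the $p$-th power $c^{a''}s'^{a'}$ to obtain
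$s'^{a'}y''$ for a new coordinate $y''$, and then $dh = s'^{a'}dy''$.
\end{proof}

\begin{prop} \label{P:ordinary}
Given finitely many nonzero forms, there are infinitely many wild $j$ such
that $z_j$ is ordinary for all of them.
\end{prop}
\begin{proof}
Suppose that $\|\theta - \alpha\,dh\|_\infty < \|\theta\|_\infty$ for some
$\alpha \in F^{\sep}$ and some $h$ as in Lemma~\ref{L:giraud}. For $j$ large,
$\theta$ and $\alpha\,dh$ then have the same norms at the $u(z,\delta)$, and
$|\alpha|$ is constant. By that lemma, $z_j$ is ordinary for $\theta$ for all
large wild $j$. Call a form \emph{critical} if it has no such approximation.
We may assume that our set of forms is nonempty, consists of critical forms,
and is Galois stable. After scaling, each has the shape
$\theta = dx - \lambda\,dt$. Below, products run over this set.

\medskip
\emph{The forms are close to each other.} A critical form minimizes
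$\|dx - \lambda'dt\|_\infty$ over $\lambda' \in F^{\sep}$, as otherwise it
would be approximated by $(\lambda'-\lambda)dt$. Write the minimum as
$\mu\|dt\|_\infty$. Any two of our forms then satisfy
\begin{equation} \label{eq:close}
|\lambda - \lambda'| \leq \mu
\end{equation}
at $v$, and hence above $U_{j-1}$ for $j$ large.

Let $j$ be large and wild, and apply Lemma~\ref{L:giraud} to $h=t$. We get
coordinates at $z_j$ and an ordering $\{\omega,\omega'\} = \{ds/s,dy\}$ such
that $dt$ is a unit multiple of $\omega$. Write $dx = f\omega' + g\,dt$ with
$f,g \in R_j[1/t]$. Here $f$ is a unit, because the blowups are isomorphisms
away from $t=0$. Thus
\begin{equation} \label{eq:frame}
\theta = f(\omega' + \phi\,\omega),
\end{equation}
where $\phi$ is $g-\lambda$ times a unit independent of $\theta$. We have
$|g-\lambda| \geq \mu$ at $v$, as otherwise $f\omega'$ would approximate
$\theta$.

We claim that at $u(z_j,\delta)$ with $\delta$ small, $|\phi|$ is the same for
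all the forms. If some $|g-\lambda|_0$ exceeds $\mu$, this follows from
\eqref{eq:close}. Otherwise, all the $|g-\lambda|$ are at most $\mu$ above
$U_j$, by the maximum principle applied to their symmetric functions. Their
product then attains its supremum at $v$, so it is a unit of $R_j[1/t]$. Hence
all the $|g-\lambda|$ are identically $\mu$, which proves the claim.

In particular, $\ord_{z_j}(\phi)$ is independent of the form, and is
nonnegative because $\prod\phi \in R_j[1/t]$. The leading coefficient also
occupies the same position in all the forms. Let $e_j$ be the sum of the
orders of the leading coefficients. It equals $w_{z_j}(\prod\phi)$ if the
coefficient of $\omega$ is leading, and $0$ otherwise. If $e_j=0$, then
\eqref{eq:frame} shows that $z_j$ is ordinary for every form. It therefore
suffices to prove that if $e_j>0$ and $j'$ is the next wild index, then
$e_{j'} \leq e_j/p$.

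\medskip
\emph{Counting zeros.} Assume $e_j>0$, and put $M = |\phi|_0$. For
$T \in \overline{k((s))}$ with $|T|<M$, the function $\prod(T+\phi)$ has the
same leading term as $\prod\phi$, so it has $e_j$ zeros in the disc $|y|<1$.
For $|T| \geq M$, it has none, because $|\phi|<M$ near the boundary of the
disc and hence throughout it. Write $\theta = A\,dy + B\,ds/s$. By
\eqref{eq:frame}, for any $T \in \overline{k((s))}$, each of the functions
\begin{equation} \label{eq:products}
\prod A, \qquad \prod(AT+B)
\end{equation}
has at most $e_j$ zeros in $|y|<1$.

The steps from $z_j$ to $z_{j'-1}$ are tame. By \eqref{eq:tame}, there are
coordinates at $z_{j'-1}$ of the form $s_1 = s^{1/N}$ and
$y_1 = (y-\alpha)/s_1^a$, with $p \nmid N$ and $\alpha \in k[s_1]$. Take
$T = s\,d\alpha/ds$. The functions \eqref{eq:products} then lie in
$R_{j'-1}[1/t]$ and have Weierstrass degree at most $e_j$ there. Moreover,
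\[
\theta = A\,d(y-\alpha) + (AT+B)\frac{ds}{s}.
\]
Substituting $s_1 = s'^n(c+y')$ and $y_1 = s'^m$ as in \eqref{eq:wild}, with
$p \mid n$ and $p \nmid m$, gives
\[
\theta = mA(y-\alpha)\frac{ds'}{s'}
+ \bigl(N(AT+B) + aA(y-\alpha)\bigr)\frac{dy'}{c+y'}.
\]
Since $y-\alpha$ is a unit of $R_{j'}[1/t]$, the leading coefficient at
$z_{j'}$ has the same order as either $A$ or $AT+B$. By the first part of the
proof applied to $j'$, the same alternative holds for all the forms. So
$e_{j'}$ is the Weierstrass degree at $z_{j'}$ of one of the functions
\eqref{eq:products}. By \eqref{eq:weierstrass}, it is at most
$e_j/n \leq e_j/p$.
\end{proof}

\section{Clean models}

We now drop Hypothesis~\ref{H:chain} and draw our conclusions.

\subsection{Resolution of turning points}

\begin{theorem} \label{T:main}
Under Hypothesis~\ref{H:main}, every sequence of blowups of $\Xbar$, each
centered at a turning point of $\calE$, is finite. Consequently, there is a
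unique clean model which is dominated by every clean model.
\end{theorem}
\begin{proof}
Suppose there is an infinite sequence. Take the $z_j$ as in
Proposition~\ref{P:chain} and $V$ as in Proposition~\ref{P:companion}. Apply
Proposition~\ref{P:zero} to the irreducible summands of $V$ with limit break
zero, and Propositions~\ref{P:forms} and~\ref{P:ordinary} to the others. We
obtain arbitrarily large $j$ for which $z_j$ is ordinary for $V$.

Let $i_0$ be the number of positive breaks of $\calE$ along $Z_j$. For each
vertex $i \leq i_0$, the number $\nu_i(z_j)$ takes its general value
$\ell_i(Z_j)$. If $i_0<d$, the only other vertex is $d$. As breaks are
nonnegative, we have (with $\nu_0=\ell_0=0$)
\[
\ell_d(Z_j) \leq \nu_d(z_j) \leq \nu_{i_0}(z_j) = \ell_{i_0}(Z_j)
\leq \ell_d(Z_j).
\]
Thus $z_j$ is not a turning point, a contradiction.

A maximal sequence therefore ends in a clean model. A clean model dominating a
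given model cannot be an isomorphism over a turning point of the latter, so it
dominates the blowup of that point. By induction, every clean model dominates
the one just constructed.
\end{proof}

Turning points of a lisse $\ell$-adic sheaf are defined from its breaks in the
same way, with $\ell_i(Z)$ the general value of $\nu_i$ on $Z$.

\begin{cor}
Any finite collection of overconvergent isocrystals and lisse $\ell$-adic
sheaves on $X$, with $\ell \neq p$, has a common clean model.
\end{cor}
\begin{proof}
We first note that a direct summand of a clean isocrystal is clean. At a node,
its breaks are continuous selections from linear functions which do not cross.
At a smooth point of $Z$, fix $b \geq 0$ and let $i$ be the number of breaks
along $Z$ which are at least $b$. The quantity $\nu_i(z) - \ell_i(Z)$ is
nonnegative and additive in direct sums, so it vanishes for each summand.

Choose a finite \'etale Galois cover of $X$ trivializing the reductions modulo
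$\ell$ of the sheaves. Apply Theorem~\ref{T:main} to the direct sum of the
given isocrystals and the isocrystal of the regular representation of this
cover. Let $I$ be the inertia group at a boundary point $z$ of the resulting
model. On an \'etale neighborhood of $z$, every irreducible representation of
$I$ in characteristic $0$ is a summand, and so has no turning point at $z$.
The Brauer character of each sheaf is an integral combination of the
characters of these representations \cite[Theorem~33]{serre}. Breaks depend
only on restrictions to $p$-subgroups, so the sheaf has no turning point at
$z$ either.
\end{proof}

\subsection{Strictness of subharmonicity}

On a clean model, the convexity and monotonicity statements in
Theorem~\ref{T:kedlaya} are equalities. The same cannot be achieved for
subharmonicity, even when all breaks are positive. This answers the question
in \cite[Remark~4.2.10]{swan2}.

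\begin{example}
On $\PP^1_k \times \PP^1_k$ with coordinates $s,y$, let $\calE$ be attached to
the character of order $p^2$ with Witt vector $(a_0,a_1) = (y/s,\,y/s^p)$. Let
$Z$ be the divisor $s=0$. By \cite{kato-swan} and \cite{cp}, the Swan
conductor along $u$ is $\max\{-p\,u(a_0), -u(a_1)\}$ whenever this number is
positive and equals the logarithmic pole order of
\[
a_0^{p-1}da_0 + da_1 = s^{-p}\Bigl((1+y^{p-1})\,dy - y^p\frac{ds}{s}\Bigr).
\]
For small $r$, the conductor along $v_r$ is therefore $p-r$ at $y=0$, $p+pr$
at $y=\infty$, and $p$ at all other points of $Z$. Hence $\ell_1(Z)=0$, and
the two sides of Theorem~\ref{T:kedlaya}(c) are $p-1$ and $0$. Blowing up a
point of $Z$ adds $B_1(Z)$ to both sides, so the inequality is strict on every
model.
\end{example}

\end{document}
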